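\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\calo}{{\cal O}}
\newcommand{\call}{{\cal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\mathop{\rm Re}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\qed}{{\hfill$\diamond$}\vspace{1.5ex}}

\title{On the holomorphicity of hyperelliptic Lefschetz fibrations with few reducible fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that a hyperelliptic symplectic Lefschetz fibration of genus $g$ is holomorphic if it has at least $20(2g+1)^2$ singular fibers for each reducible one, and in particular if all its fibers are irreducible. This confirms two conjectures of Siebert and Tian. Examples show that the quadratic growth in $g$ cannot be improved.
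\end{abstract}

\tableofcontents
\vspace{4ex}

\addcontentsline{toc}{section}{Introduction}
\noindent{\Large\bf Introduction}
\vspace{1.5ex}

\noindent
Let $q:M\to S^2$ be a \emph{symplectic Lefschetz fibration (SLF)} of a closed oriented four-manifold. Thus $q$ has finitely many critical points, at most one in each fiber, and near each of them it is the product of two oriented complex coordinates. We write $g$ for the genus of the smooth fibers, $\mu$ for the number of singular fibers and $t$ for the number of reducible ones. The fibration is \emph{hyperelliptic} if its monodromy commutes with a hyperelliptic involution, which is automatic for $g=2$. It is \emph{holomorphic} if it is isomorphic to a holomorphic Lefschetz fibration of a complex surface over $\PP^1$.

Siebert and Tian \cite{st1} described hyperelliptic SLF's as two-fold covers of rational ruled surfaces with symplectic branch locus; related descriptions are due to Smith \cite{smith} and Fuller \cite{fuller}. In \cite[Remark 2.2]{st1} they put forward two conjectures: a hyperelliptic SLF should be holomorphic if $t=0$, and more generally if $\mu$ is large compared to $t$. They mentioned $\mu/t>18$ as a possible condition. Some condition is needed, by the examples of Ozbagci and Stipsicz \cite{os}. In \cite{st2} Siebert and Tian proved the first conjecture for $g=2$ and transitive monodromy, and restated the second for $g=2$ as a linear bound on $t$. For $t>0$ the positive results known to us are stable ones, which apply after fiber sum with many copies of a standard fibration \cite{auroux}, \cite{kk}, \cite{ek}.

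We show that the branch locus can be made algebraic whenever $\mu\ge 20(2g+1)^2t$ (Theorem~\ref{main}). This proves both conjectures in every genus, with no assumption on the monodromy. We also construct, for infinitely many $g$, non-holomorphic hyperelliptic SLF's with $\mu/t>g^2/26$ (Theorem~\ref{examples}). So the bound is optimal up to an absolute factor, and no constant independent of $g$ will do. We do not determine the best constant. For $g=2$ we obtain $500$, and whether $18$ suffices in this genus remains open.

As in \cite[\S2]{st2}, we write the branch locus as the zero set of a polynomial whose coefficients solve a Cauchy--Riemann equation, and deform this equation to the standard one. The danger is that multiple components appear. We avoid them by maximizing a function that involves the discriminant. Its Lagrange multiplier is a multivalued pseudo-holomorphic section, and a uniform estimate follows from the elementary symmetric functions of its values. This can be seen as a quantitative form of automatic transversality \cite{hls}. Reducible fibers destroy the required negativity of the degree. We restore it by multiplying the multiplier by its divided differences.
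\vspace{2ex}

\noindent
The symplectic isotopy problem for smooth plane curves has recently been solved in a preprint of Gu, which we know only through \cite[\S1.1]{lls}. Li, Li and Sun \cite{lls} give another proof, treat nodal curves, and determine the Hurwitz orbits for all positive powers of the full twist in the Artin braid group. Their Theorem~18.1 covers the part of our result in which $t=0$ and some section of the ruling is disjoint from the branch locus or contained in it. We claim no novelty for that case, and our proof does not use these works.

\section{Hyperelliptic fibrations and Weierstrass polynomials}
Throughout, $g\ge2$ and $\mu>0$. We also assume that no vanishing cycle is contractible. Nothing is lost by this, since contracting $(-1)$-spheres in fibers lowers $\mu$ and $t$ by the same amount, and blow-ups preserve holomorphicity.

\begin{theorem}\label{main}
Every hyperelliptic SLF with
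\[
 \mu\ \ge\ 20\,(2g+1)^2\,t
\]
is holomorphic. More precisely, it is isomorphic to the relatively minimal resolution of a two-fold cover of a Hirzebruch surface branched along an algebraic curve.
\end{theorem}

We first recall what is needed from \cite[Theorem 1.2 and its proof]{st1}. A hyperelliptic SLF is obtained, by resolving a two-fold cover, from a differentiable $\PP^1$-bundle $X\to\PP^1$ and a \emph{branch surface} $B\subset X$ with 2-divisible homology class. The surface $B$ covers the base with degree $2g+2$ and is unbranched except over $\mu$ points. Near each of these it is holomorphic in a suitable trivialization $(z,w)$, and the fiber contains one exceptional point:
\begin{itemize}
\item for an irreducible fiber of $q$, a simple tangency $w^2=z$;
\item for a fiber with components of genera $h\le g-h$, an \emph{infinitely close point} of multiplicity $m=2h+1$, that is, $m$ branches $w=c_jz^2+O(z^3)$ with distinct $c_j$.
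\end{itemize}
The braid monodromy of $B$ determines the monodromy of $q$, and the latter determines $q$ up to isomorphism \cite{kas}. If $B$ is an algebraic curve in a Hirzebruch surface, then $q$ is holomorphic.

To write down equations for branch surfaces, fix integers $d\ge2$ and $n,r\ge0$. Put $L=\calo(n)$, and view the Hirzebruch surface $\FF_n$ as $L$ together with a section at infinity $S$, so $S^2=-n$. Fix a holomorphic section $a_0$ of $\calo(r)$ with simple zeros, distinct points $s_1,\ldots,s_t\in\PP^1$ where $a_0\ne0$, and integers $2\le m_l\le d-1$. By a \emph{polynomial} we mean
\[
 P\ =\ a_0w^d+a_1w^{d-1}+\ldots+a_d\,,\qquad w\in L\,,
\]
where $(a_1,\ldots,a_d)$ is a smooth section of the holomorphic vector bundle
\[
 E\ =\ \bigoplus_{k=1}^d\calo(r+kn)\Big(-\sum_{l=1}^t2\max(0,m_l-d+k)\,s_l\Big)\,.
\]
For holomorphic $P$, the condition at $s_l$ says that $P\in(z^2,w)^{m_l}$. Let $B_P\subset\FF_n$ be the zero locus of $P$. We denote the roots by $w_1,\ldots,w_d$, and put
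\[
 w_{ij}=w_i-w_j\,,\qquad D=a_0^{2d-2}\prod_{i<j}w_{ij}^2\,.
\]
If $P$ is holomorphic near $s_l$, the discriminant $D$ vanishes there to order at least $2m_l(m_l-1)$. Equality holds precisely when $B_P$ has an infinitely close point of multiplicity $m_l$ at $w=0$ and the other roots are simple.

We call $P$ \emph{generic} if it is holomorphic near every $s_l$ with equality in this bound, and all other zeros of $D$ are transverse, positive and distinct from the zeros of $a_0$. An \emph{isotopy} is a continuous family of generic polynomials. It changes the braid monodromy only by Hurwitz moves and conjugation.

Our numerical hypothesis will be
\begin{equation}\label{hyp}
 r+(d-1)(5n+4)\ >\ 10(d-1)\,t\,.
\end{equation}
It implies that $E$ is globally generated. Indeed, the $k$-th summand has degree at least $r+n-(k-1)(2t-n)$, and if $n<2t$ then (\ref{hyp}) gives $r>(d-1)(2t-n)$. By Bertini's theorem the generic holomorphic polynomials then form a non-empty Zariski open set. In particular they are all isotopic.

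\begin{theorem}\label{poly}
Assume (\ref{hyp}). Let $P_0$ be a generic polynomial that is holomorphic over a non-empty open set containing the zeros of $a_0D$. Then $P_0$ is isotopic to a holomorphic polynomial.
\end{theorem}

The proof occupies the next two sections. The following lemma connects it with Theorem~\ref{main}.

\begin{lemma}\label{section}
Every hyperelliptic SLF has a branch surface in some $\FF_n$ of one of the following forms, where $P_0$ is generic and holomorphic near the zeros of $a_0D$:
\begin{enumerate}
\item $B=B_{P_0}$, with $d=2g+2$, $n\in\{0,1\}$ and $m_l=2h_l+1$;
\item $B=S\cup B_{P_0}$, with $d=2g+1$ and $r=0$.
\end{enumerate}
\end{lemma}
\pf
Consider almost complex structures $J$ on $X$ that are standard on the fibers and make the projection pseudo-holomorphic. Locally such a $J$ is given by a function $b$, and its pseudo-holomorphic sections are the solutions of $\db w=b(z,w)$. Take $b=0$ in the local models near the critical fibers. Elsewhere, the requirement that $B$ be $J$-holomorphic prescribes $b$ only along $B$. For generic $J$ of this kind, every $J$-holomorphic section not contained in $B$ is therefore regular, and so has self-intersection at least $-1$.

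The structure $J$ is tamed by a form deformation equivalent to a K\"ahler form \cite[\S1]{st2}. The section class of square $0$ or $-1$ has non-zero Gromov--Witten invariant, so it is represented by a stable $J$-holomorphic curve \cite{ms}. This curve consists of one section $S$ and some fibers. Hence $S^2=-n\le0$.

Suppose that $S\not\subset B$. Then $n\le1$. By positivity of intersections we can perturb $S$, keeping it holomorphic near the critical fibers, so that it meets $B$ positively and transversely in $r$ points of non-critical fibers. After an isotopy, $B$ and $S$ are holomorphic near these fibers as well.

Suppose that $S\subset B$. Then $S$ meets the rest of $B$ only in infinitely close points. At such a point choose coordinates with $S=\{w=0\}$, and replace $w$ by $w/z^2$. This elementary transformation lowers $S^2$ by $2$ and separates $S$ from the other sheets. It produces an infinitely close point of multiplicity $2g+2-m\le2g-1$ away from $S$. The resolved cover is unchanged. So we may assume that $S$ is disjoint from the rest of $B$.

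In both cases $X\setminus S$ is an affine line bundle of degree $n=-S^2$. Identify it with $L$, holomorphically near the finitely many special fibers, in such a way that the singular points of $B$ lie on the zero section and are tangent to it. Let $a_0$ vanish at the $r$ fibers found above, and put $P_0=a_0\prod(w-w_i)$, the product being over the sheets other than $S$.
\qed

\noindent{\em Proof of Theorem~\ref{main}.}
Take $P_0$ as in the lemma. Counting the zeros of $D$ gives
\begin{equation}\label{count}
 (d-1)(2r+nd)\ =\ \mu-t+\sum_l2m_l(m_l-1)\,.
\end{equation}
The right-hand side is at least $\mu\ge20(d-1)^2t$. Hence $r+nd/2\ge10(d-1)t$, which implies (\ref{hyp}). By Theorem~\ref{poly} we may replace $P_0$ by a holomorphic polynomial without changing the fibration.
\qed

\begin{corollary}
Consider hyperelliptic SLF's of genus $g$ with $\mu\ge20(2g+1)^2t$ whose monodromy is transitive on the $2g+2$ branch points. For even $g$ they are determined up to isomorphism by the numbers of singular fibers of each type. For odd $g$ these numbers leave at most two possibilities.
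\end{corollary}
\pf
Transitivity forces case 1 of Lemma~\ref{section}. Given $n\in\{0,1\}$, equation (\ref{count}) determines $r$. The generic holomorphic polynomials form a connected family, also when $a_0$ and the $s_l$ vary. Finally $r$ is even, because $B$ is 2-divisible. So for even $g$, equation (\ref{count}) taken modulo $4$ determines $n$.
\qed

\section{A regularized Cauchy--Riemann equation}
Let $P_0$ be as in Theorem~\ref{poly}, and fix Hermitian metrics on all bundles. There is a smooth $L$-valued $(0,1)$-form $b(z,w)$ on the base, depending on $w\in L_z$ and compactly supported in the total space of $L$, such that the roots of $P_0$ satisfy $\db w_i=b(z,w_i)$. We choose $b$ to vanish over a non-empty open set $U$ containing the zeros of $a_0D(P_0)$. Let $\Omega\subset\PP^1\setminus U$ be the projection of its support.

In terms of the coefficients of $P$, the equation $\db w_i=b(z,w_i)$ is only H\"older continuous. We therefore modify it where roots are close to each other. Almost complex structures on symmetric products that respect the diagonal strata were used for a similar purpose by Donaldson and Smith \cite{ds}. We need the following quantitative version, which is proved in the appendix.

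\begin{lemma}\label{merge}
There is a constant $C=C(d)$ such that for every $\eps>0$ there is a smooth map $\Pi:\C^d\to\C^d$, commuting with permutations and with multiplication by unit complex numbers, with these properties:
\begin{enumerate}
\item $|\Pi_k(w)-w_k|\le C\eps$, $|d\Pi|\le C$ and $\sum\Pi_k(w)=\sum w_k$.
\item $\Pi(w)=w$ if all $|w_{ij}|\ge C\eps$, and $\Pi_k$ is locally independent of $w_i$ where $|w_{ik}|>C\eps$.
\item Where $|w_{ij}|<\eps$ we have $\Pi_i=\Pi_j$, and $\Pi$ locally depends on $w_i,w_j$ only through $w_i+w_j$.
\end{enumerate}
\end{lemma}

We apply $\Pi$ in the fibers of $L$ and consider, for $\tau\in[0,1]$, the equation
\begin{equation}\label{eq}
 \db w_i\ =\ (1-\tau)\,b\big(z,\Pi_i(w_1,\ldots,w_d)\big)\,,\qquad i=1,\ldots,d\,.
\end{equation}
Near a polynomial with multiple roots, the roots fall into clusters. By property 3, the right-hand side translates each cluster as a whole. Its velocity is a smooth function of the centers of mass of the clusters, and these are holomorphic in the coefficients. So (\ref{eq}) takes the form
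\[
 \db P\ =\ (1-\tau)\,\beta(z,P)
\]
for sections of $E$, with $\beta$ smooth and $\beta=0$ over $U$. For small $\eps$, the pair $(0,P_0)$ is a solution. The solutions with $\tau=1$ are the holomorphic polynomials.

From now on $C$ denotes positive constants that depend only on $P_0$, $b$ and the other fixed data. They do not depend on $\eps$ or on the solution. Properties 1 and 3 give $|\Pi_i-\Pi_j|\le C|w_{ij}|$. Hence every solution satisfies
\begin{equation}\label{basic}
 |\db w_i|\le C\,,\qquad|\db w_{ij}|\le C|w_{ij}|\,,\qquad|\db D|\le C|D|\,.
\end{equation}
We will repeatedly use the \emph{similarity principle} \cite[\S2.3]{ms}: a $W^{1,4}$ section $e$ of a line bundle with $|\db e|\le C|e|$ is locally a holomorphic function times a continuous function without zeros. So either $D\equiv0$, or $D$ has finitely many zeros. In the second case we call the solution \emph{reduced}.

\begin{lemma}\label{class}
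A reduced solution $(\tau,P)$ determines an isotopy class $[P]$ of generic polynomials, which is a locally constant function of the solution. If $P$ is generic, then $[P]$ is the class of $P$. If $P$ is holomorphic, then $[P]$ contains holomorphic polynomials.
\end{lemma}
\pf
Choose small disjoint discs around the zeros of $a_0D$. Over the discs around the $s_l$ and the zeros of $a_0$, the section $P$ is holomorphic. Over any other disc, the description of (\ref{eq}) by clusters gives
\[
 P\ =\ a_0\prod_\alpha P_\alpha\big(z,w-u_\alpha(z)\big)\,.
\]
Here $u_\alpha$ is the center of mass of a cluster, which is smooth, and $P_\alpha$ is monic with holomorphic coefficients.

Add small holomorphic perturbations to $P$, respectively to the $P_\alpha$, and cut them off near the boundary circles, where $D\neq0$. By Bertini's theorem, almost every constant perturbation in a holomorphic frame gives a generic polynomial. Define $[P]$ as its class.

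Genericity is a condition on the holomorphic data alone. On a complex line in the space of these data, its failure is an analytic condition. Two generic perturbations are therefore joined by linear interpolation, with the parameter moved slightly into the complex plane to avoid a discrete set. This shows that $[P]$ is well defined. For nearby solutions the same discs can be used, and $P_\alpha$ and $u_\alpha$ vary continuously. Interpolating also the $u_\alpha$, and the polynomials outside the discs, proves local constancy.

For the last two assertions, use the zero perturbation and a general small global holomorphic section of $E$, respectively.
\qed

Our estimates rest on one elementary fact. A \emph{multisection} of a line bundle $\cal N$ on $\PP^1$ is a bounded unordered tuple $f=\{f_1,\ldots,f_k\}$, defined outside a finite set and given there locally by $C^1$ sections. We put $\|f\|=\sup\max_i|f_i|$.

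\begin{lemma}\label{multi}
Let $f$ be a multisection with $|\db f_i|\le\Lambda|f_i|+\theta$ for all $i$, where $\theta\in L^4(\PP^1)$.
\begin{enumerate}
\item If $\deg{\cal N}<0$, then $\|f\|\le C\|\theta\|_{L^4}$.
\item For any $\cal N$ and any disc $W$ of radius at least $\rho$, we have $\|f\|\le C\big(\|\theta\|_{L^4}+\sup_W\max_i|f_i|\big)$.
\end{enumerate}
Here $C$ depends only on $\cal N$, $k$, $\Lambda$ and $\rho$.
\end{lemma}
\pf
Otherwise there is a sequence with $\|f\|=1$ for which the right-hand side, taken with $C=1$, tends to zero. The elementary symmetric functions $e_j(f)$ are bounded sections of ${\cal N}^j$, and
\[
 |\db e_j(f)|\ \le\ j\Lambda\,e_j(|f_1|,\ldots,|f_k|)+C\theta\,.
\]
By boundedness, $\db e_j(f)$ has no mass on the exceptional finite set. So the $e_j(f)$ are bounded in $W^{1,4}$. A subsequence converges uniformly, and weakly in $W^{1,4}$, to sections $e_j^\infty$. The tuples $f$ converge uniformly to the roots of the limit polynomial, so the $e_j^\infty$ do not all vanish identically.

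Let $j$ be the largest index with $e_j^\infty\not\equiv0$. At every point at most $j$ of the limiting roots are non-zero. Hence $e_j(|f_1|,\ldots,|f_k|)$ converges uniformly to $|e_j^\infty|$, and we obtain $|\db e_j^\infty|\le j\Lambda|e_j^\infty|$. By the similarity principle the zeros of $e_j^\infty$ are isolated and positive. In case 1 this contradicts $\deg{\cal N}<0$. In case 2 it contradicts the vanishing of $e_j^\infty$ on a disc.
\qed

Fix concentric discs $V\Subset V'\Subset U$ whose closures contain neither a point $s_l$ nor a zero of $a_0$. Let $\phi\ge0$ be smooth, supported in $V'$ and equal to $1$ on $V$. We measure the size of a solution by the number $R\ge1$ defined by
\[
 R^{\,2\,d!}\ =\ 1+\sum_{k=1}^d\Big(\int\phi\,|a_k|^2\Big)^{d!/k}.
\]
The $a_k$ are holomorphic on $V$, so $|w_i|\le CR$ over a smaller disc. Apply Lemma~\ref{multi}(2) to the multisection $\{a_0w_i\}$, and use the maximum principle near the zeros of $a_0$. We obtain, on all of $\PP^1$,
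\begin{equation}\label{size}
 |a_0w_i|\le CR\,,\qquad|a_k|\le CR^k\,,\qquad|D|\le CR^{d(d-1)}\,.
\end{equation}
For $z_0\in\overline V$ put
\[
 \Psi(P,z_0)\ =\ \log|D(z_0)|-(d^2-d+1)\log R\,.
\]
By (\ref{size}) we have $\Psi\le C-\log R$. Thus
\begin{equation}\label{proper}
 \Psi\ge-A\quad\Longrightarrow\quad R\le Ce^A\ \mbox{ and }\ |D(z_0)|\ge e^{-A}\,.
\end{equation}
By elliptic regularity, the triples $(\tau,P,z_0)$ solving (\ref{eq}) with $\Psi\ge-A$ form a compact set of reduced solutions.

\section{Study of the linearized equation}
Let $\call:W^{1,4}(E)\to L^4(\Lambda^{0,1}\otimes E)$ be the linearization of (\ref{eq}) with respect to $P$. It is a real-linear Fredholm operator. We write $d\Psi$ for the derivative of $\Psi$ with respect to $P$, with $z_0$ fixed. The point of the next proposition is that $C_0$ does not depend on $A$.

\begin{proposition}\label{key}
Assume (\ref{hyp}). There is a constant $C_0$ such that, for every $A$ and all $\eps<\eps_0(A)$, the following holds. Let $(\tau,P)$ solve (\ref{eq}), let $z_0$ be a maximum point of $|D|$ on $\overline V$, and assume $\Psi(P,z_0)\ge-A$. Then $\call$ is surjective. If moreover $d\Psi$ vanishes on $\ker\call$, then
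\[
 |d\Psi(Q)|\le C_0\qquad\mbox{whenever}\qquad\call Q=-\beta(\cdot,P)\,.
\]
\end{proposition}
\pf
We study $L^{4/3}$ sections $\xi$ of $\calo(-2)\otimes E^*$ such that
\begin{equation}\label{adj}
 \re\int\xi(\call Q)\ =\ \sigma\,d\Psi(Q)\quad\mbox{for all }Q\,,
\end{equation}
where $\sigma\in\{0,1\}$. If $\call$ is not surjective, there is such a $\xi\ne0$ with $\sigma=0$. If $\call$ is surjective and $d\Psi$ vanishes on its kernel, there is one with $\sigma=1$. In either case $\xi$ is smooth except for a simple pole at $z_0$, and it is holomorphic outside $\Omega\cup V'$.

Put $\delta=\min\big(1,\min_{i\ne j}|w_{ij}(z_0)|\big)$. By (\ref{size}) and (\ref{proper}), both $R$ and $1/\delta$ are bounded in terms of $A$. We write $o(1)$ for quantities that tend to zero with $\eps$, uniformly for fixed $A$.
\vspace{1ex}

\noindent\emph{Step 1: The multisections.}
Let $\gamma$ be a holomorphic section of $\calo(2t)$ with divisor $2\sum s_l$. Let $\gamma_0$ be a holomorphic section of $\calo(1)$ of supremum norm $1$ that vanishes at $z_0$. Define
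\[
 \eta_i=\gamma_0\gamma\;\xi\Big(\frac P{w-w_i}\Big)\,,\qquad
 \eta_{ij}=\gamma_0\gamma^2\;\xi\Big(\frac P{(w-w_i)(w-w_j)}\Big)=\gamma\,\frac{\eta_i-\eta_j}{w_{ij}}\,,
\]
and $u_{ij}=(\eta_i-\eta_j)\,\eta_{ij}$. These take values in line bundles of degrees $2t-n-1$, $4t-2n-1$ and $6t-3n-2$ respectively.

We check that they are bounded. In this step only, the constants may depend on $P$ and $\xi$. For a polynomial $Q$ in $w$ of degree at most $d$, the norm $\|Q\|_\rho=\max_{|w|=\rho}|Q|$ is comparable to the modulus of the leading coefficient times $\prod\max(\rho,|v|)$, where $v$ runs over the roots. Near $s_l$ the norm of $E$ is comparable to
\[
 \max\big(\|Q\|_1,\ |z|^{-2m_l}\|Q\|_{|z|^2}\big)\,.
\]
Division by $w-w_i$ increases it by a factor of at most $C|z|^{-2}$, and $\gamma$ compensates for this.

Near a zero of $a_0$ put $\langle w\rangle=\max(1,|w|)$. Then $\|P\|_1$ is comparable to $|a_0|\prod\langle w_j\rangle$, and
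\[
 |\eta_i|\le C\|P\|_1/\langle w_i\rangle\,,\qquad|\eta_{ij}|+|u_{ij}|+|\eta_j|^2\le C/\langle w_j\rangle\,.
\]
So $\eta_i$, $\eta_{ij}$ and $u_{ij}$ are multisections. We also see that, near a zero of $a_0$,
\begin{equation}\label{pole}
 |\eta_i|\prod_{j\ne i}\big(|u_{ij}|+|\eta_j|^2\big)\ \le\ C|a_0|\,.
\end{equation}
Put $T=\|\{\eta_i\}\|$ and $T_1=T+\|\{\eta_{ij}\}\|$. In Steps 2 to 4 we prove that
\begin{equation}\label{goal}
 T\ge1\quad\Longrightarrow\quad T\sqrt\delta\le C\,.
\end{equation}

\noindent\emph{Step 2: Differential inequalities.}
Outside $\Omega\cup V'$ all three multisections are holomorphic.

Over $V'$ the roots are holomorphic, and away from $z_0$ the form $\db\xi$ comes from $d\log R$. If $q_k$ is the coefficient of $w^{d-k}$ in $Q$, the definition of $R$ and (\ref{size}) give $|(\db\xi)(Q)|\le C\sum_kR^{-k}|q_k|$. For the two polynomials occurring in $\eta_i$ and $\eta_{ij}$ we have $|q_k|\le CR^{k-1}$ and $|q_k|\le CR^{k-2}$ respectively. Since $u_{ij}=w_{ij}\eta_{ij}^2/\gamma$, we get over $V'$
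\begin{equation}\label{src}
 |\db\eta_i|\le C/R\,,\qquad|\db\eta_{ij}|\le C/R^2\,,\qquad|\db u_{ij}|\le C|u_{ij}|^{1/2}/R\,.
\end{equation}

Over $\Omega$, and away from the zeros of $D$, we use the roots as coordinates. A variation $v=(v_i)$ of the roots corresponds to $Q=-\sum v_iP/(w-w_i)$. With $\hat\eta_i=\eta_i/(\gamma_0\gamma)$, equation (\ref{adj}) says in local holomorphic frames that, for all $v\in\C^d$,
\begin{equation}\label{adjroot}
 \re\sum_i(\partial_{\bar z}\hat\eta_i)\,v_i\ =\ -(1-\tau)\re\sum_k\hat\eta_k\;d_wb(z,\Pi_k)\big(d\Pi_k(v)\big)\,.
\end{equation}
Let $\chi$ be the indicator function of the part of $\Omega$ where some $|w_{ij}|\le C\eps$, with $C$ from Lemma~\ref{merge}. Take $v$ with only its $i$-th entry non-zero. By Lemma~\ref{merge}(2), only indices $k$ with $|w_{ik}|\le C\eps$ contribute to (\ref{adjroot}). For these, replacing $\hat\eta_k\,d_wb(z,\Pi_k)$ by $\hat\eta_i\,d_wb(z,w_i)$ causes an error of at most $C\eps T_1\chi$. Moreover $\sum_kd\Pi_k(v)=v_i$. Hence
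\[
 \big|\db\eta_i-{\cal A}(z,w_i)\eta_i\big|\ \le\ C\eps T_1\chi\,,
\]
where ${\cal A}(z,w)$ is real-linear, uniformly bounded and uniformly Lipschitz in $w$.

If $|w_{ij}|<\eps$, then Lemma~\ref{merge}(3) and (\ref{adjroot}) give $\db\eta_i=\db\eta_j$. So in all cases
\[
 |\db(\eta_i-\eta_j)|\ \le\ C|\eta_i-\eta_j|+C\min(1,|w_{ij}|)\,|\eta_j|+C|w_{ij}|T_1\chi\,.
\]
Combine this with (\ref{basic}) and $\min(1,|w_{ij}|)\le|w_{ij}|^{1/2}$. We get over $\Omega$
\begin{equation}\label{omega}
\begin{aligned}
 |\db\eta_i|&\le C|\eta_i|+CT_1\chi\,,\\
 |\db\eta_{ij}|&\le C|\eta_{ij}|+C|\eta_j|+CT_1\chi\,,\\
 |\db u_{ij}|&\le C|u_{ij}|+C|u_{ij}|^{1/2}|\eta_j|+CT_1^2\chi\,.
\end{aligned}
\end{equation}

We claim that $\|\chi\|_{L^4}=o(1)$. Where $\chi=1$ we have $|D|/\|D\|=o(1)$, by (\ref{size}) and (\ref{proper}). If the claim failed, a sequence of sections $D/\|D\|$ would converge uniformly to a non-zero solution of $|\db e|\le C|e|$ vanishing on a set of positive measure. This contradicts the similarity principle.
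\vspace{1ex}

\noindent\emph{Step 3: A bound for the divided differences.}
By Lemma~\ref{multi}(2) and the choice of $z_0$, we have $\|D\|\le C|D(z_0)|$. Since $D$ is holomorphic on $V'$, there is a disc $W\subset V'$ of fixed radius around $z_0$ on which $|D|\ge\|D\|/C$.

The multisection $G_{ij}=D/w_{ij}^2$ satisfies $|\db G_{ij}|\le C|G_{ij}|$. By Lemma~\ref{multi}(2), one of its branches has modulus at least $\|G\|/C$ somewhere in $\frac12W$. In a holomorphic frame over $W$ this branch is holomorphic, has no zeros and is bounded by $C\|G\|$. Harnack's inequality for $\log(C\|G\|/|G_{ij}|)$ shows that $|G_{ij}(z_0)|\ge\|G\|/C$. Thus $\|G\|\le C\|D\|/\delta^2$.

It follows that $|w_{ij}|\ge\delta/C$ on $W$ for all $i\ne j$, and so $|\eta_{ij}|\le CT/\delta$ on $W$. Now apply Lemma~\ref{multi}(2) to $\{\eta_{ij}\}$, using (\ref{src}) and (\ref{omega}). This gives $T_1\le C\big(T/\delta+1+o(1)T_1\big)$. For $T\ge1$ and small $\eps$ we conclude that
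\begin{equation}\label{lip}
 T_1\ \le\ CT/\delta\,.
\end{equation}

\noindent\emph{Step 4: Products of negative degree.}
Let $\lambda\ge1$ be a constant to be fixed below, and write $C_\lambda$ for constants that also depend on $\lambda$. For $I\subset\{1,\ldots,d\}\setminus\{i\}$ put
\[
 H_{i,I}\ =\ \frac{\eta_i^{2d-2}}{a_0}\ \prod_{j\in I}u_{ij}\prod_{j\notin I\cup\{i\}}\lambda\eta_j^2\,.
\]
These are bounded, by (\ref{pole}). For fixed $k=|I|$ they form a multisection of a line bundle of degree
\[
 (d-1)(8t-4n-4)+k(2t-n)-r\,.
\]
This degree is negative. For $n\ge2t$ that is clear. For $n<2t$ the degree is largest at $k=d-1$, and there its negativity is exactly (\ref{hyp}).

Let $\|H\|$ be the supremum of all $|H_{i,I}|$, and put $F_{ij}=\max(|u_{ij}|,\lambda|\eta_j|^2)$. Then
\[
 \max_I|H_{i,I}|\ =\ |a_0|^{-1}|\eta_i|^{2d-2}\prod_{j\ne i}F_{ij}\,.
\]
Remove from $\PP^1$ fixed small discs in $U\setminus\overline{V'}$ around the zeros of $a_0\gamma$. On what remains we have
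\begin{equation}\label{F}
 \frac{|\eta_i|^2}{CR}\ \le\ F_{ij}\ \le\ C_\lambda\frac{T^2}\delta\,.
\end{equation}
The upper bound follows from (\ref{lip}). For the lower bound, note that $|w_{ij}|\le CR$ and that one of $|\eta_j|$ and $|\eta_i-\eta_j|$ is at least $|\eta_i|/2$. By the maximum principle, $\max_i|\eta_i|\ge T/C$ at some point outside the removed discs. Therefore
\begin{equation}\label{low}
 \|H\|^{1/(2d-2)}\ \ge\ T^2/(C\sqrt R)\,.
\end{equation}

Over $\Omega$ we use (\ref{omega}) and $|u_{ij}|^{1/2}|\eta_j|\le\lambda^{-1/2}F_{ij}$. The product rule gives
\[
 |\db H_{i,I}|\ \le\ C|H_{i,I}|+C\lambda^{-1/2}\|H\|+C_\lambda T_1^{4d-4}\chi\,.
\]
By (\ref{lip}) and (\ref{low}), the last term has $L^4$ norm $o(1)\|H\|$ for fixed $\lambda$.

Over $V'$ we use (\ref{src}) and the lower bound in (\ref{F}), which give
\[
 |\eta_i|\,\big(|\db u_{ij}|+|\db(\lambda\eta_j^2)|\big)\ \le\ C_\lambda\,|\eta_i|\,F_{ij}^{1/2}/R\ \le\ C_\lambda F_{ij}/\sqrt R\,.
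\]
With $e=2d-2$, the product rule, the upper bound in (\ref{F}) and (\ref{low}) now yield
\begin{align*}
 |\db H_{i,I}|&\le\frac{C_\lambda}{\sqrt R}\,|\eta_i|^{e-1}\prod_{j\ne i}F_{ij}
 \ \le\ \frac{C_\lambda}{\sqrt R}\,\|H\|^{1-1/e}\Big(\prod_{j\ne i}F_{ij}\Big)^{1/e}\\
 &\le\frac{C_\lambda}{\sqrt R}\,\|H\|^{1-1/e}\,\frac T{\sqrt\delta}
 \ \le\ \frac{C_\lambda}{T\sqrt\delta}\,\|H\|\,.
\end{align*}

Elsewhere $\db H_{i,I}=0$. Applying Lemma~\ref{multi}(1) for each $k$, we obtain
\[
 \|H\|\ \le\ \Big(C\lambda^{-1/2}+\frac{C_\lambda}{T\sqrt\delta}+o(1)\Big)\|H\|\,.
\]
Fix $\lambda$, independently of $A$, so that the first term in the bracket is at most $1/3$. Then take $\eps$ so small that the last term is at most $1/3$. Since $\|H\|>0$, this proves (\ref{goal}).
\vspace{1ex}

\noindent\emph{Step 5: Conclusion.}
If $\sigma=0$ and $\xi\ne0$, then $T>0$, and a large multiple of $\xi$ violates (\ref{goal}). So $\call$ is surjective.

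Now let $\sigma=1$. The pole of $\xi$ comes from the term $\log|D(z_0)|$ in $\Psi$. Hence
\[
 \eta_i(z_0)\ =\ \kappa\sum_{j\ne i}\frac1{w_{ij}(z_0)}\,,
\]
where $\kappa$ is independent of $i$ and $|\kappa|\ge1/C$. There is a unit complex number $\zeta$ with $|\re(w_{ij}/\zeta)|\ge|w_{ij}|/C$ at $z_0$ for all pairs, because only $\binom d2$ directions have to be avoided. Number the roots by increasing $\re(w_i/\zeta)$. Then at $z_0$
\[
 \re\sum_{k=1}^dk\,\zeta\sum_{j\ne k}\frac1{w_{kj}}\ =\ \sum_{k>j}(k-j)\re\frac\zeta{w_{kj}}\ \ge\ \frac1{C\min|w_{ij}|}\,.
\]
So $T\ge1$ implies $T\ge1/(C\delta)$. Together with (\ref{goal}) this gives $\sqrt T\le CT\sqrt\delta\le C$. Thus $T\le C$ in any case. Finally, if $\call Q=-\beta(\cdot,P)$, then (\ref{adj}) gives
\[
 |d\Psi(Q)|\ \le\ C\int_\Omega\sum_i|\hat\eta_i|\,|b(z,\Pi_i)|\ \le\ CT\ \le\ C_0\,.
\]
This completes the proof.
\qed

\noindent{\em Proof of Theorem~\ref{poly}.}
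Choose $z_*\in V$ with $D(P_0)(z_*)\ne0$, and put $A=2C_0-\Psi(P_0,z_*)$. Take $\eps<\eps_0(A)$ so small that $(0,P_0)$ solves (\ref{eq}). Consider the function
\[
 2C_0\,\tau+\Psi(P,z_0)
\]
on the set of triples with $z_0\in\overline V$, $(\tau,P)$ a reduced solution and $[P]=[P_0]$. Wherever it is at least its value at $(0,P_0,z_*)$, we have $\Psi\ge-A$. By compactness and Lemma~\ref{class} it attains a maximum, say at $(\tau,P,z_0)$. Proposition~\ref{key} applies at this point.

Since $\call$ is surjective, the solutions near $(\tau,P)$ form a manifold with tangent space $\{(\dot\tau,Q):\call Q=-\dot\tau\beta(\cdot,P)\}$. All of them have class $[P_0]$. By maximality $d\Psi$ vanishes on $\ker\call$. So along a curve of solutions with $\dot\tau=1$, our function has derivative at least $2C_0-C_0>0$. This is impossible unless $\tau=1$. Hence $P$ is holomorphic, and Lemma~\ref{class} finishes the proof.
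\qed

\section{Non-holomorphic fibrations with few reducible fibers}
We now show that the bound in Theorem~\ref{main} has the right order of growth. We start from a twisted fiber sum of genus two, as in \cite{os}, and add to its branch locus a curve of high degree that meets it in a bounded number of points.

\begin{theorem}\label{examples}
For every $g\ge10$ with $g\equiv2\pmod8$ there is a non-holomorphic hyperelliptic SLF of genus $g$ with
\[
 \mu=2(g^2+6g+16)\,,\qquad t=52\,.
\]
\end{theorem}

The proof uses two classical facts about holomorphic families of curves of genus at least two over a Riemann surface of finite type.
\begin{itemize}
\item \emph{Rigidity} \cite{is}. Two non-constant holomorphic maps from the universal cover of the base to Teichm\"uller space coincide if they are equivariant for the same homomorphism to the mapping class group.
\item \emph{Fixed part} \cite[Theorem 7.22]{schmid}. The monodromy invariants in the first rational cohomology of a fiber form a sub-Hodge structure. In particular their dimension is even.
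\end{itemize}

\pf
Write $g=4k+2$, so that $k\ge2$ is even. In $\PP^2$ consider the sextic $B_1$ with equation
\[
 f\ =\ (x_1x_2-x_0^2)(x_1x_2-2x_0^2)(x_1x_2-3x_0^2)\,.
\]
Its only singularities are two infinitely close triple points. Let $s$ be a general quartic form; it vanishes transversely at 24 smooth points of $B_1$. Let $B_2$ be the curve of degree $8k$ defined by
\[
 \sum_{j=0}^kc_j\,s^{2j}f^{k-j}\ =\ 0\,,
\]
where the $c_j$ are general forms of degree $2(k-j)$. It meets $B_1$ only in these 24 points, and it is smooth elsewhere by Bertini's theorem. At each of the 24 points, $(s,f)$ are local coordinates, and $B_1\cup B_2$ has an infinitely close point of odd multiplicity $k+1$.

Projection from a general point turns $B_1\cup B_2$ into a branch surface in $\FF_1$ of degree $8k+6=2g+2$. Let $M\to\PP^1$ be the associated fibration. It has 26 reducible fibers. By (\ref{count}), its number of singular fibers is
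\[
 26+(8k+6)(8k+5)-24-48k(k+1)\ =\ g^2+6g+16\,.
\]
In the same way $B_1$ alone defines a genus two fibration $M_1\to\PP^1$, with six irreducible and two reducible singular fibers.

Let $Y\subset H_1(\Sigma_2;{\mathbb Q})$ be the span of the vanishing cycles of $M_1$, where $\Sigma_2$ is a smooth fiber. The monodromy invariants are the annihilator of $Y$, so $\dim Y$ is even. It is not zero, since there are irreducible singular fibers. The surface $M_1$ is birational to $y^2=f$, which maps onto the elliptic curve $v^2=(u-1)(u-2)(u-3)$ by $u=x_1x_2/x_0^2$ and $v=y/x_0^3$. So there are non-zero invariants, and $\dim Y=2$.

Let $\varphi_1$ be the Dehn twist along a curve whose class lies neither in $Y$ nor in $Y^\perp$. Then $\dim(Y+\varphi_1Y)=3$. Hence the monodromy invariants of the twisted fiber sum $M_1\#_{\varphi_1}M_1$ have dimension one.

The class $\varphi_1$ descends to a mapping class of the sphere with the six marked points coming from $B_1$. Represent it by a diffeomorphism that fixes the points coming from $B_2$, and lift this to a hyperelliptic mapping class $\varphi$ of genus $g$. Then $N=M\#_\varphi M$ is a hyperelliptic SLF with the stated numbers $\mu$ and $t$. Its monodromy preserves the set of six points. Forgetting the other points gives the monodromy of $M_1\#_{\varphi_1}M_1$ modulo the hyperelliptic involution, with trivial monodromy around the additional critical values.

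Suppose that $N$ is holomorphic. Let $h$ be the classifying map from the universal cover of the set of regular values to the Teichm\"uller space ${\cal T}_g$. It is non-constant, because the monodromy contains Dehn twists. The hyperelliptic involution $\iota$ commutes with the monodromy, so rigidity gives $\iota\circ h=h$. Thus $h$ takes values in the fixed locus of $\iota$, which is ${\cal T}_{0,2g+2}$.

Compose $h$ with the forgetful map to ${\cal T}_{0,6}={\cal T}_2$. The result is holomorphic, and it is equivariant for the monodromy of $M_1\#_{\varphi_1}M_1$. Pulling back the universal curve and dividing by the deck group gives a holomorphic family of genus two curves with this monodromy. Its invariants have dimension one, which contradicts the theorem of the fixed part.
\qed

\begin{remark}\rm
These examples have $\mu/t>g^2/26$, and already for $g=26$ they have $\mu/t>32$. So the condition $\mu/t>18$ is not sufficient in every genus. Along the sequence $g\equiv2\pmod8$, the best constant in Theorem~\ref{main} lies between $g^2/26$ and $20(2g+1)^2$.
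\end{remark}

\addcontentsline{toc}{section}{Appendix: Merging nearby roots}
\vspace{2ex}
\noindent{\Large\bf Appendix: Merging nearby roots}
\vspace{1.5ex}

\noindent
We prove Lemma~\ref{merge} by means of pairwise fusion with a concave penalty, a device known from cluster analysis in statistics. By scaling we may assume $\eps=1$. For $x\in\C$ put
\[
 \psi(x)=|x|-\frac{|x|^2}{4d}\quad\mbox{if }|x|\le2d\,,\qquad\psi(x)=d\quad\mbox{if }|x|\ge2d\,.
\]
This function is 1-Lipschitz. Moreover, $\psi(x)+|x|^2/4d$ is convex and at least $|x|$. Since $\sum_{i<j}|x_i-x_j|^2\le d\sum|x_i|^2$, the function
\[
 \Phi_w(x)\ =\ \frac12\sum_i|x_i-w_i|^2+\sum_{i<j}\psi(x_i-x_j)
\]
is strictly convex on $\C^d$. Let $\Pi^0(w)$ be its minimum point. The map $\Pi^0$ is continuous and has the required symmetries. The Lipschitz bound on $\psi$ gives $|\Pi^0_i-w_i|\le d-1$. Translation invariance of the second sum gives $\sum\Pi_i^0=\sum w_i$.

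Suppose that the $w_i$ split into groups at mutual distances greater than $4d$. Minimizing for each group separately gives a point near which the terms linking different groups are constant. This point is a local minimum of $\Phi_w$, hence the minimum. So $\Pi^0(w)=w$ if all $|w_{ij}|>4d$, and $\Pi_k^0$ is locally independent of $w_i$ where $|w_{ik}|>4d^2$.

Now let $|w_{ij}|<2$, $x=\Pi^0(w)$ and $y=(x_i-x_j)/2$. Replace $x_i$ and $x_j$ by their mean. This has three effects:
\begin{itemize}
\item the quadratic part of $\Phi_w$ drops by at least $|y|^2-|y|\,|w_{ij}|$;
\item the term $\psi(x_i-x_j)$ drops by at least $2|y|-|y|^2/d$;
\item for each other index $k$, the sum $\psi(x_i-x_k)+\psi(x_j-x_k)$ rises by at most $|y|^2/2d$.
\end{itemize}
The total drop is at least $|y|(2-|w_{ij}|)+|y|^2/2$, so minimality forces $y=0$. On the subspace $x_i=x_j$, the function $\Phi_w$ depends on $w_i,w_j$ only through $w_i+w_j$, up to an additive constant. The same is therefore true of $\Pi^0$ where $|w_{ij}|<2$.

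Finally, let $\Pi$ be the convolution of $\Pi^0$ with a smooth radial probability density supported in the ball of radius $1/2$. Since $\Pi^0(w)-w$ is bounded, $d\Pi$ is bounded. The other properties pass to $\Pi$, with $|w_{ij}|<2$ replaced by $|w_{ij}|<1$ and the remaining thresholds increased by $1$.
\qed

\end{document}
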